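\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbf C}
\def\R{\mathbf R}
\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\PP{\mathbf P}
\def\A{\mathbf A}
\def\OO{\mathcal O}
\def\e{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Pic{\operatorname{Pic}}
\def\Supp{\operatorname{Supp}}
\def\Eff{\Lambda_{\rm eff}}

\title{Height zeta functions of birational models of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the theorem of Batyrev and Tschinkel on height zeta functions to varieties and heights which do not come from a fan. Suppose that the complement of an adjoint divisor of a big line bundle embeds in a toric variety. We show that an upper bound for one neighbouring class then implies the expected pole and an asymptotic formula with a power saving. Over any number field, this gives unconditional results for an open cone of ample classes on every smooth blow-up of a toric variety, for all big classes off the anticanonical ray on the blow-up of $\PP^n$ in $n+2$ general points, and for almost all big classes on split quartic del Pezzo surfaces. For heights on a $d$-dimensional torus defined by conical functions, we prove the theorem for H\"older exponents greater than $1-1/d$, and show that it fails at $1-1/d$.
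\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Y$ be a smooth projective geometrically rational variety over a number field $F$. An adelic metric on a line bundle is called {\em H\"older} if it comes from an integral model at almost all places and if, at each remaining place $v$, the norms of nonvanishing local sections are locally H\"older continuous on $Y(F_v)$. Products of real powers of the resulting heights will be called {\em H\"older heights}. Each of them is attached to a class $L\in\Pic(Y)_\R$. For a dense open subset $U\subset Y$ and a function $H:U(F)\to\R_{>0}$ we put
$$
N(U,H,B)=\#\{x\in U(F)\mid H(x)\le B\},\qquad
Z(U,H,s)=\sum_{x\in U(F)}H(x)^{-s}.
$$

\begin{dfn}
Let $a>0$ and let $b$ be a positive integer. The series $Z(U,H,s)$ is {\em of type $(a,b)$} if it converges for $\Re(s)>a$ and if, for some $\delta>0$, the function $(s-a)^bZ(U,H,s)$ extends holomorphically to $\Re(s)>a-\delta$, has polynomial growth in vertical strips, and does not vanish at $a$.
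\end{dfn}

The passage to the counting function is a Tauberian theorem.

\begin{theo}[{\cite[Appendix]{CLT}}]\label{taub}
If $Z(U,H,s)$ is of type $(a,b)$, then there are a polynomial $P$ of degree $b-1$ and a number $\delta'>0$ such that
$$
N(U,H,B)=B^aP(\log B)+O(B^{a-\delta'}).
$$
\end{theo}

\begin{dfn}
Let $\Eff(Y)\subset\Pic(Y)_\R$ be the closed cone of effective divisors, and let $L$ be {\em big}, that is, interior to this cone. We write $a(L)$ for the least $a$ with $aL+K_Y\in\Eff(Y)$, and $b(L)$ for the codimension of the smallest face of $\Eff(Y)$ containing $a(L)L+K_Y$.
\end{dfn}

These are the invariants of the conjecture of Batyrev and Manin \cite{BM}. Batyrev and Tschinkel \cite{BT} considered a toric variety with torus $T$ and the canonical height $H$ of a big line bundle $L$. They proved that $(s-a(L))^{b(L)}Z(T,H,s)$ extends to $\Re(s)\ge a(L)$ and is nonzero at $a(L)$. For split tori, power savings were obtained by de la Bret\`eche \cite{Br1} and by Chambert-Loir and Tschinkel \cite{CLT}. Other metrics on toric varieties are treated in \cite{Es,Hu,San}, and the anticanonical asymptotic has been extended to compactifications of solvable groups in \cite{TTT}. In all these works a group acts on the variety with an open orbit. We replace the action by a condition on the adjoint class.

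\begin{dfn}
A big class $L$ is {\em adjoint toric} if $a(L)L+K_Y$ is the class of an effective $\R$-divisor $\Delta$ such that $Y\setminus\Supp\Delta$ is isomorphic to an open subset of a smooth projective toric variety over $F$. The torus need not be split.

A class {\em has linear growth} if an associated height $H$ satisfies $N(U,H,B)\ll_\e B^{1+\e}$ for some dense open $U$ and all $\e>0$.
\end{dfn}

Linear growth is preserved by adding an effective divisor and by taking convex combinations. Our main result is the following.

\begin{theo}\label{main}
Let $L$ be adjoint toric, with divisor $\Delta$, and assume that $-K_Y+\theta\Delta$ has linear growth for some $\theta<1$. Then there is a dense open $U_0\subset Y$ such that $Z(U,H,s)$ is of type $(a(L),b(L))$ for every dense open $U\subset U_0$ and every H\"older height $H$ attached to $L$.

If $Y$ is toric, then both assumptions hold for every big $L$, and one can take $U_0=T$.
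\end{theo}

The last assertion contains the main theorem of \cite{BT}. Note that the conclusion implies linear growth for $\theta=1$. Thus, among the big classes $-K_Y+\theta\Delta$ with $\theta>0$, the upper bound and the asymptotic formula with a power saving hold on half-lines with the same endpoint. In the next theorem no hypothesis on growth is left.

\begin{theo}\label{uncond}
The conclusion of Theorem \ref{main} holds over every number field in the following cases.

{\rm (i)} There is a birational morphism $\nu:Y\to X$ to a smooth projective toric variety, with exceptional prime divisors $E$, and
$$
L=\nu^*L_0+\sum \epsilon_EE,\qquad L_0\ \text{big},\qquad a(L_0)\epsilon_E>-\epsilon_0 .
$$
Here $\epsilon_0>0$ depends only on $\nu$. These classes form an open cone which meets the ample cone.

{\rm (ii)} $Y$ is the blow-up of $\PP^n$, $n\ge2$, in $n+2$ rational points in general position, and $L$ is any big class not proportional to $K_Y$.

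{\rm (iii)} $Y$ is a split del Pezzo surface of degree $4$, and $L$ is any big class with $b(L)\le4$.

{\rm (iv)} $Y$ is a smooth split cubic surface, and $L$ is any big class with $b(L)\le 4$ and $a(L)(-K_Y\cdot L)>4$.
\end{theo}

\begin{coro}
In the situations of Theorems \ref{main} and \ref{uncond} there are $\delta'>0$ and a polynomial $P$ of degree $b(L)-1$ such that
$$
N(U,H,B)=B^{a(L)}P(\log B)+O(B^{a(L)-\delta'}).
$$
\end{coro}

In (iii) the omitted classes lie in sixteen planes of a six-dimensional space. In (iv), let $E_1,\dots,E_6$ be disjoint lines. Of the cube of ample classes $-K_Y+\sum c_iE_i$, $0<c_i<1$, only the simplex $\sum c_i\le1$ is omitted.

The closest earlier work on such surfaces known to us is that of Frei and Loughran \cite{FL}. By summing over the fibres of a conic bundle, they obtained asymptotic formulas for classes in the plane spanned by $K_Y$ and the fibre. For $n=2$, the asymptotic formula on the ray omitted in (ii) is due to de la Bret\`eche \cite{Br2} over $\Q$, and to Bernert and Derenthal \cite{BD} over number fields.

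\medskip

The same method applies to heights on a torus which are not defined on any single compactification. Let $T$ be a torus of dimension $d$, with character lattice $M$ and cocharacter lattice $N$, and let $G$ be the Galois group of its splitting field. For $x\in T(F_v)$ define $\overline x_v\in N_\R$, up to the action of $G$, by $\langle m,\overline x_v\rangle=-\log|m(x)|_v$. A {\em conical function} is a continuous $G$-invariant function $\varphi$ on $N_\R$ which is positively homogeneous of degree one. It defines a height
$$
H_\varphi(x)=\prod_v e^{\varphi(\overline x_v)} .
$$
Piecewise linear functions on a fan give the heights of \cite{BT}. General conical functions occur in the theory of adelic line bundles on the open variety $T$; see \cite{YZ,PA}.

Assume that $\varphi>0$ outside $0$. Let $a(\varphi)$ be the least $a$ for which the compact convex set
$$
\mathcal F_a=\{m\in M^G_\R\mid a\varphi(n)+\langle m,n\rangle\ge1\ \text{ for all }n\in N\setminus0\}
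$$
is nonempty. This set is a version of the Fine interior of a polytope \cite{Ba}. Let $\mathcal N$ be the set of those $n$ for which equality holds on all of $\mathcal F_{a(\varphi)}$, and put
$$
b(\varphi)=\#(\mathcal N/G)-\dim(\operatorname{span}\mathcal N)^G .
$$

\begin{theo}\label{conical}
{\rm (i)} Let $\varphi$ be a positive conical function which is H\"older continuous on the unit sphere with an exponent greater than $1-1/d$, for instance a convex one. Then $\mathcal N$ is finite and $Z(T,H_\varphi,s)$ is of type $(a(\varphi),b(\varphi))$.

{\rm (ii)} The exponent is optimal. For $T=\mathbf G_m^d$, $d\ge2$, there is a positive conical function with H\"older exponent $1-1/d$ such that $Z(T,H_\varphi,s)$ converges for $s>1$, while $(s-1)^kZ(T,H_\varphi,s)\to\infty$ as $s\to1^+$ for every $k$.
\end{theo}

We have not been able to remove the growth assumption from Theorem \ref{main}. Doing so would give, for each $\e>0$, the bound $O(B^{1+\e})$ for the anticanonical height on a dense open subset of a split cubic surface. The anticanonical class of a variety which is not toric is never adjoint toric. Some condition on $L$ is in any case necessary, since the conclusion fails for certain rational Fano varieties \cite{BT2}. We compute neither $\delta'$ nor the coefficients of $P$.

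\medskip

Section 2 contains three technical statements: on integrals over cones, on values of polynomials, and on interpolation. In Section 3 we lift rational points to Cox coordinates and prove a geometric sieve with a power saving. In Section 4 we study heights which differ from a toric height only in codimension two. Their zeta functions are approximated by series which are easy to continue, and the three lines theorem carries the approximation across the abscissa of convergence. Theorems \ref{main} and \ref{uncond} are deduced in Section 5, and Theorem \ref{conical} in Section 6. The appendix supplies the upper bound needed for Theorem \ref{uncond}(ii).

\section{Technical theorems}

Let $W\subset\R^r$ be a linear subspace with a Lebesgue measure $dt$, and let $\kappa_1,\dots,\kappa_r\ge0$. We set
\begin{equation}\label{cone}
\begin{gathered}
\kappa(t)=\sum\kappa_it_i,\qquad \ell(t)=\sum t_i+\kappa(t),\\
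\Lambda^*=W\cap\R^r_{\ge0},\qquad \Phi=\Lambda^*\cap\ker\kappa,\qquad b=\dim\Phi .
\end{gathered}
\end{equation}
We write $\mathbf 1_i$ for the $i$-th basis vector of $\R^r$. The letters $I$ and $J$ always denote complementary subsets of $\{1,\dots,r\}$. The following proposition takes the place of the iterated residues in \cite[Section 2]{BT}.

\begin{prop}\label{laplace}
Fix $c,t_0>0$. There is $\delta_0\in(0,1)$ with the following property. Let $\sigma_s(t)$ be continuous on $\C\times\R^r$, entire in $s$, and zero unless all $t_i\ge-t_0$. Suppose that
$$
|\sigma_s(t+h\mathbf 1_i)-\sigma_s(t)|\le A(1+|s|)e^{-ct_i}
$$
for all $i$, $t$, $h\ge0$ and $0\le\Re(s)\le2$. Then
$$
(s-1)^b\int_We^{-(s-1)\ell(t)-\kappa(t)}\sigma_s(t)\,dt
$$
extends holomorphically from $1<\Re(s)\le2$ to $1-\delta_0\le\Re(s)\le2$. It is $O(A(1+|s|)^{b+1})$ there, uniformly in $\sigma$ and $A$.
\end{prop}

\begin{proof}
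Taking $t_i=-t_0-1$ shows that $\sigma_s\ll A(1+|s|)$. Let $P_i\sigma_s(t)$ be $\lim_{h\to\infty}\sigma_s(t+h\mathbf 1_i)$ if $t_i\ge0$, and $0$ otherwise. The limits are uniform in the other variables, so the operators $P_i$ commute, and
$$
\sigma_s=\sum_J\ \prod_{j\in J}(1-P_j)\prod_{i\in I}P_i\,\sigma_s .
$$
The term with index $J$ is the indicator function of $t_I\ge0$ times a function $\sigma_{s,J}(t_J)$. The latter vanishes unless all $t_j\ge-t_0$. Applying first the factor $1-P_j$ with the largest $t_j$, we get
\begin{equation}\label{decay}
\sigma_{s,J}(u)\ll A(1+|s|)e^{-c|u|},\qquad |u|=\max|u_j| .
\end{equation}

We integrate this term first over the polyhedra
$$
\Pi_u=\{t\in W\mid t_J=u,\ t_I\ge0\}.
$$
Such a polyhedron contains no line. It has $O(1)$ vertices, all of size $O(|u|)$, and its recession cone is a face of $\Lambda^*$. Triangulate the cone over $\Pi_u$ without adding rays. This cuts $\Pi_u$ into $O(1)$ direct sums $\Theta+\sum_k\R_{\ge0}v_k$, where $\Theta$ is a simplex spanned by vertices and the $v_k$ are linearly independent generators of edges of $\Lambda^*$.

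The integral of $e^{-(s-1)\ell-\kappa}$ over one piece is the product of a Jacobian of size $O((1+|u|)^r)$, the mean of the integrand over $\Theta$, and
$$
\prod_k\big((s-1)\ell(v_k)+\kappa(v_k)\big)^{-1}.
$$
At most $b$ of the $v_k$ lie in $\ker\kappa$, and the other factors are bounded for $\Re(s)\ge1-\delta_0$ if $\delta_0$ is small. On $\Theta$ the forms $\kappa$ and $\ell$ are bounded below, and $\ell\ll|u|$. Hence the mean is entire in $s$, and is $\ll e^{O(\delta_0|u|)}$ in our strip. For small $\delta_0$, the remaining integral over $u$ converges by \eqref{decay} and satisfies the stated bound.
\end{proof}

Part (iii) of the next lemma is a form of Ekedahl's sieve \cite{Ek,Bh}, proved as usual by elimination.

\begin{lem}\label{poly}
Fix $n\ge0$ and $d,m\ge1$. There is $\eta>0$ with the following property. Let $\mathcal B=\Z^n\cap\prod[-B_i,B_i]$, where $1\le B\le B_i\le B^*$. All polynomials below have degree at most $d$.

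{\rm (i)} Let $f\in\C[x]$ have a coefficient of modulus at least $1$. The proportion of $x\in\mathcal B$ with $|f(x_1/B_1,\dots,x_n/B_n)|\le\xi$ is $O(\xi^\eta+B^{-1})$.

{\rm (ii)} Let $f\in\Z[x]$ be nonzero, with coefficients bounded by $A_0$, and let $q\le B$. The proportion of $x\in\mathcal B$ with $q\mid f(x)$ is $O((A_0/q)^\eta)$.

{\rm (iii)} Let $f_1,\dots,f_m\in\Z[x]$ have coefficients bounded by $A_0$. Assume that they are not all zero and have no common nonconstant factor. For $u\ge1$, the proportion of $x\in\mathcal B$ for which the $f_j(x)$ have a common squarefree divisor $q>(A_0u)^{2^n}$ is
$$
O_\e\big((A_0B^*)^\e(u^{-1}+B^{-1})\big).
$$
\end{lem}

\begin{proof}
Everything is clear for $n=0$. Write $x=(x',x_n)$.

Consider a polynomial in one variable over $\C$ or $\Q_p$ having a coefficient of absolute value at least $1$. Factor it. If $|x|\le1$ and $|f(x)|\le\xi$ with $\xi$ small, then $x$ lies within $O(\xi^{1/d})$ of a root. In the $p$-adic case this holds for all $\xi<1$, with constant $1$.

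In $n$ variables, expand $f$ in powers of $x_n$, and choose a coefficient $f_0(x')$ which itself has a coefficient of absolute value at least $1$. Use induction where $|f_0(x')|\le\xi^{1/2}$, and the case of one variable elsewhere. This proves (i). It also shows that, for primitive $f$, the solutions modulo $p^k$ have density at most $nd\,p^{-k/(2^nd)}$. Dividing $f$ by its content and using the Chinese remainder theorem, we obtain (ii).

We prove (iii) by induction on $n$. By Gauss's lemma the $f_j$ are coprime in $\Q(x')[x_n]$. B\'ezout's identity and Cramer's rule give a nonzero $f_0\in\Z[x']$ in the ideal which they generate in $\Z[x]$, of bounded degree and with coefficients $\ll A_0^{O(1)}$. The proportion of $x'$ with $f_0(x')=0$ is $O(1/B)$. For any other $x'$, the integer $q$ divides $f_0(x')$, which leaves $O((A_0B^*)^\e)$ choices.

Write $q=q_0q_1$, where $q_0$ is the greatest common divisor of $q$ and all coefficients of all the $f_j(x',\cdot)$. These coefficients, as polynomials in $x'$, again satisfy the hypothesis. So the case $q_0>(A_0u)^{2^{n-1}}$ is covered by induction. Otherwise $q_1>u$, and $x_n$ lies in at most $d^{\omega(q_1)}$ classes modulo $q_1$. Each class has proportion $O(u^{-1}+B^{-1})$.
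\end{proof}

\begin{lem}\label{lines}
Let $F_0,F_1,\dots$ be holomorphic on $1-\delta_0\le\Re(s)\le2$, with $F_j(s)\ll2^{Cj}(1+|s|)^k$. Suppose that on each line $\Re(s)=\sigma\in(1,2]$ one has $F_j(s)\ll_\sigma2^{-\eta j}(1+|s|)^k$, where $\eta>0$ does not depend on $\sigma$. Then, for some $\delta>0$, the series $\sum F_j$ converges locally uniformly on $|\Re(s)-1|\le\delta$, and its sum is $O((1+|s|)^k)$.
\end{lem}

\begin{proof}
Apply the three lines theorem to $F_j(s)/(s+1)^k$ on the strip $1-\delta_0\le\Re(s)\le1+\delta$. For $\Re(s)\ge1-\delta$ the left edge has weight at most $2\delta/\delta_0$. If $\delta$ is small, the resulting bound is $O(2^{-\eta j/2})$.
\end{proof}

\section{Cox coordinates on toric varieties}

Let $X$ be a smooth projective toric variety over $F$ with torus $T$. Let $D_1,\dots,D_r$ be its $F$-irreducible boundary divisors, and let $F_i$ be the field of definition of a geometric component of $D_i$. Put
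$$
V=\prod_{i=1}^rR_{F_i/F}\A^1\ \supset\ R=\prod_{i=1}^rR_{F_i/F}\mathbf G_m .
$$
The rays of the fan define a surjection $\pi:R\to T$, whose kernel $R_0$ is the torus dual to $\Pic(X_{\overline F})$. This map extends to an $R_0$-torsor $\pi:V^\circ\to X$. The complement $V\setminus V^\circ$ is geometrically a union of coordinate subspaces of codimension at least two \cite{Cox}. The use of this torsor for counting goes back to Salberger \cite{Sal}. For nonsplit tori see Santens \cite{San}.

Let $L_0\in\Pic(X)_\R$ be big, and let $H_0$ be its canonical height. Canonical metrics are H\"older, since for a very ample class they are given by maxima of monomials. After scaling we assume that $a(L_0)=1$. Then
$$
L_0=\sum(1+\kappa_i)D_i,\qquad\kappa_i\ge0 .
$$
Evaluation on the $D_i$ embeds $W=\Pic(X)_\R^*$ in $\R^r$. In the notation \eqref{cone}, $\Lambda^*$ is the cone dual to $\Eff(X)$, and $b=b(L_0)$.

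Let $S$ be a finite set of places containing the archimedean ones. We enlarge it whenever necessary, and spread out all varieties and morphisms over $\OO_S$. Put $F_S=\prod_{v\in S}F_v$. For $t\in\R^r$, let $\gamma_t\in R(F_S)$ have $i$-th component $e^{t_i/[F_i:\Q]}$ at the archimedean places and $1$ at the others. For $t\in W$ it belongs to $R_0(F_S)$.

The group $T(F)/\pi(R(F))$ embeds in $H^1(F,R_0)$, which is finite because $R_0$ is flasque \cite{CS}. Choose representatives $x_k$, with $x_1=1$, and put $\pi_k=x_k\pi$. Points of $V^\circ(\OO_S)$ will be called {\em primitive}.

\begin{lem}\label{param}
For sufficiently large $S$ the following statements hold.

{\rm (i)} Every $x\in T(F)$ equals $\pi_k(y)$ for a unique $k$ and a primitive $y$, which is unique up to $R_0(\OO_S)$.

{\rm (ii)} There is a Lipschitz function $\chi\ge0$ with compact support in $V^\circ(F_S)$ such that $\chi(1)>0$ and
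$$
\sum_{u\in R_0(\OO_S)}\int_W\chi(\gamma_t^{-1}uy)\,dt=1\qquad(y\in V^\circ(F_S)).
$$

{\rm (iii)} There are locally H\"older functions $\lambda_k$ on $V^\circ(F_S)$ such that, for primitive $y\in R(F)$ and $t\in W$,
$$
H_0(\pi_k(y))=\exp\big(\ell(t)+\lambda_k(\gamma_t^{-1}y)\big).
$$
\end{lem}

\begin{proof}
(i) Write $x=\pi_k(y)$ with $y\in R(F)$. For $v\notin S$, Lang's theorem and Hensel's lemma show that $y\in R_0(F_v)V^\circ(\OO_v)$. The class group of $R_0$ is finite \cite[Chapter 5]{PR}. So for large $S$ one element of $R_0(F)$ makes $y$ primitive. Uniqueness holds because $\pi_k$ is a torsor over $\OO_S$.

(ii) By the unit theorem for tori \cite[Chapter 5]{PR}, the subgroup $R_0(\OO_S)\times\gamma_W$ is closed and cocompact in $R_0(F_S)$. The group $R_0(F_S)$ acts properly on $V^\circ(F_S)$. The quotient is open and closed in $X(F_S)$, and hence compact. Take a nonnegative compactly supported Lipschitz function which is positive at $1$ and somewhere on each orbit of the subgroup. Divide it by its integral over the orbits.

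(iii) Let $s_i$ be the canonical section of $\OO(D_i)$. Its pullback has the same divisor as $N_{F_i/F}(y_i)$. Therefore
$$
\lambda_{i,v}(y)=\log\big(|N_{F_i/F}(y_i)|_v/\|s_i(\pi_k(y))\|_v\big)
$$
extends to a locally H\"older function on $V^\circ(F_v)$, and vanishes on $V^\circ(\OO_v)$ for $v\notin S$. Put $\lambda_k=\sum_{v\in S}\sum_i(1+\kappa_i)\lambda_{i,v}$. The product formula gives the assertion for $t=0$, and $\lambda_k(\gamma_t^{-1}y)=\lambda_k(y)-\ell(t)$.
\end{proof}

Now let $\Gamma\subset X$ be a closed subset of codimension at least two. The closed set
$$
\Gamma_k=\pi_k^{-1}(\Gamma)\cup(V\setminus V^\circ)
$$
is $R_0$-stable and has codimension at least two in $V$. Let $f_j$ be equations for it; we suppress their dependence on $k$.

A {\em slice} is a fibre of one of the projections $V\to V_J$, $y\mapsto y_J$. Call a slice {\em bad} if it meets $\Gamma_k$ in a nonempty set of codimension at most one in the slice. The bad slices lie over a constructible, nondense, $R_0$-stable subset of $V_J$. Hence the closure of their union meets $R$ in the preimage under $\pi_k$ of a proper closed subset of $T$. Let $U_\Gamma\subset T$ be the complement of all these subsets, for all $J$ and $k$. The case $I=\emptyset$ shows that $U_\Gamma$ does not meet $\Gamma$. If $\Gamma$ is $T$-stable, then the subsets of $V_J$ are $R$-stable, and so $U_\Gamma=T$.

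Fix a dense open $U\subset U_\Gamma$ and a projective embedding of $X$. Let $d_v$ be the induced distance on $X(F_v)$. Choose forms $h_j$ of a common degree $e$ whose zero set on $X$ is $X\setminus U$, and put
$$
\delta_v(x)=\min\big(1,\ \max_j|h_j(x)|_v/\|x\|_v^e\big).
$$
The $h_j$ pull back under $\pi_k$ to polynomials on $V$, which we denote by the same letters. They are eigenfunctions of $R_0$, and their common zero set is $V\setminus\pi_k^{-1}(U)$.

For $y\in V(\OO_S)$, let $P(y)$ be the set of $v\notin S$ at which $y$ reduces into $\Gamma_k$. For $v\notin S$ put $\delta_v(y)=\max_j|h_j(y)|_v$. For $v\in S$ and $y\in V^\circ(F_v)$ put $\delta_v(y)=\delta_v(\pi_k(y))$. On the support of $\chi$, this is comparable to $\max_j|h_j(y)|_v$. Finally, let
$$
\mathcal Y_k=V(\OO_S)\cap\pi_k^{-1}(U)(F),\qquad
Q(y)=\prod_{v\in S\cup P(y)}\delta_v(y)^{-1}\quad(y\in\mathcal Y_k).
$$
With $q_v$ the order of the residue field, we have $\prod_{v\in P(y)}q_v\le Q(y)$. For primitive $y$, the number $Q(y)$ depends only on $x=\pi_k(y)$, and we also write it as $Q(x)$.

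A geometric sieve for split toric varieties over $\Q$ was proved by Huang \cite{Hu}. We need a version which saves a power of $Q$ in arbitrarily unbalanced boxes.

\begin{prop}\label{sieve}
There is $\eta>0$ such that, for all $\e>0$, $t\in W$ and $A\ge1$,
$$
\#\{y\in\mathcal Y_k\mid \gamma_t^{-1}y\in\Supp\chi,\ Q(y)\ge A\}\ll_\e e^{(1+\e)\sum t_i}A^{-2\eta}.
$$
The set is empty unless all $t_i\ge-t_0$, for a constant $t_0$.
\end{prop}

\begin{proof}
Each $y_i$ is a nonzero element of a fixed $\Z$-lattice in $F_i$. Its coordinates are bounded by $B_i=Ce^{t_i/[F_i:\Q]}$, with $C$ constant. So we may assume that all $B_i\ge1$, which gives $t_0$. The box then has $O(e^{\sum t_i})$ points, and we may also assume that $A$ is large. Put $B^*=\max B_i$.

Fix a small $\rho>0$. Implied constants in exponents will not depend on $\rho$. Among the $r+1$ numbers $B=A^{\rho^{2j}}$, $1\le j\le r+1$, there is one for which no $B_i$ lies in $(B^{\rho^2},B]$. Let $J$ be the set of indices with $B_i\le B^{\rho^2}$.

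Fix a value of $y_J$ which occurs. The corresponding slice is not bad, and one of the $h_j$, say $h$, does not vanish identically on it. Multiply $h$ and the $f_j$ by a fixed integer, so that they have integral coefficients in the lattice coordinates. Let $\widetilde h$ and $\widetilde f_j$ be their norms to $\Q$, regarded as polynomials in the $n$ lattice coordinates of $y_I$. Their coefficients are bounded by a number $A_0$ with
$$
A_0\ll B^{O(\rho^2)},\qquad A_0\ll (B^*)^{O(1)}.
$$
The $\widetilde f_j$ have no common nonconstant factor. Indeed, over $\C$ the conjugates of $f_j$ involve disjoint sets of variables, and the $f_j$ have no such factor on the slice.

We now discard two sets of points $y_I$.

(a) Those with $|h(\gamma_t^{-1}y)|_v\le1/B$ for some archimedean $v$. Write $h=\sum_\beta h_\beta(y_J)y_I^\beta$ and choose $\beta$ with $h_\beta(y_J)\ne0$. The product formula gives $|h_\beta(y_J)|_v\gg B^{-O(\rho^2)}$. Since $h$ is an eigenfunction of $\gamma_t$, so is $h_\beta$, and its eigenvalue is $e^{O(|t_J|)}$. Thus $h(\gamma_t^{-1}y)$, as a polynomial in $\gamma_t^{-1}y_I$, has a coefficient $\gg B^{-O(\rho^2)}$. Let $\eta'\le1$ be the exponent of Lemma \ref{poly}. By part (i) of that lemma, these points have proportion $\ll B^{-\eta'/2+O(\rho^2)}$.

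(b) Those for which the $\widetilde f_j(y)$ have a common squarefree divisor greater than $B'=(A_0B^\rho)^{2^n}$. By Lemma \ref{poly}(iii), they have proportion $\ll(B^*)^\e B^{-\rho}$. Note that $B'\ll B^{O(\rho)}$.

Consider a remaining point with $Q(y)\ge A\ge B^{1/\rho^2}$. The archimedean factors of $Q(y)$ contribute $\ll B^{[F:\Q]}$. So if $\rho$ is small, $\widetilde h(y)$ has a divisor greater than $B$ composed of primes lying below $S\cup P(y)$. Each prime below $P(y)$ divides all the $\widetilde f_j(y)$. Hence this divisor has radical $\ll B'$.

Removing prime factors one at a time, we find a divisor $q$ of $\widetilde h(y)$ with radical $\ll B'$ and $B/B'\ll q\le B$. There are $O(B^\rho)$ integers up to $B$ with a given radical, and so $\ll B^{O(\rho)}$ possible $q$. By Lemma \ref{poly}(ii), the remaining points have proportion $\ll B^{-\eta'+O(\rho)}$.

For small $\rho$ the total proportion is $\ll(B^*)^\e B^{-\rho}$. We conclude by summing over $y_J$, with $2\eta=\rho^{2r+3}$.
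\end{proof}

Summing over dyadic values of $A$, we obtain for every $\sigma>1$
\begin{equation}\label{moment}
\int_We^{-\sigma\ell(t)}\sum_{y\in\mathcal Y_k}\chi(\gamma_t^{-1}y)\,Q(y)^\eta\,dt<\infty .
\end{equation}
By Lemma \ref{param}, it follows that
\begin{equation}\label{moment2}
\sum_{x\in U(F)}H_0(x)^{-\sigma}Q(x)^\eta<\infty .
\end{equation}
What matters below is that $\eta$ is independent of $\sigma$.

\section{Analytic properties of corrected height zeta functions}

We keep the notation of Section 3, and write $\mathfrak p_v$ for the prime ideal at a finite place $v$.

\begin{dfn}\label{corr}
A {\em correction along $\Gamma$} is a family of functions $g_v:U(F_v)\to\R$ satisfying the following conditions for some $S$, some $\alpha>0$ and some integer $C\ge2$.

(i) For $v\in S$ one has $|g_v(x)|\le C(1-\log\delta_v(x))$ and
$$
|g_v(x)-g_v(x')|\le C\,d_v(x,x')^\alpha\big(\delta_v(x)\delta_v(x')\big)^{-C}.
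$$

(ii) For $v\notin S$ one has $g_v(x)=0$ unless $x$ reduces into $\Gamma$. If it does, and $\delta_v(x)=q_v^{-n}$, then $|g_v(x)|\le Cn\log q_v$, and $g_v$ is constant on the class of $x$ modulo $\mathfrak p_v^{Cn}$.

For $x\in U(F)$ we put $g(x)=\sum_vg_v(x)$.
\end{dfn}

At any single place (ii) implies (i), so $S$ may be enlarged. Corrections form a real vector space.

\begin{theo}\label{core}
Let $L_0$ be a big class on $X$, let $U\subset U_\Gamma$ be a dense open subset, and let $g$ be a correction along $\Gamma$.

{\rm (i)} If $|\tau|$ is small enough, then $Z(U,H_0e^{\tau g},s)$ converges for all $s>a(L_0)$.

{\rm (ii)} Suppose that the same convergence holds for some $\tau>1$. Then $Z(U,H_0e^g,s)$ is of type $(a(L_0),b(L_0))$.
\end{theo}

As before we may assume that $a(L_0)=1$. Since $|g|\ll1+\log Q$, estimate \eqref{moment2} gives (i) for $1<s\le2$, and hence for all $s>1$. The proof of (ii) occupies the rest of this section.

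Put $H=H_0e^g$ and $Z(s)=Z(U,H,s)$. We have $H=(H_0e^{\tau g})^{1/\tau}H_0^{1-1/\tau}$. H\"older's inequality and \eqref{moment2} give, for every $\sigma>1$,
\begin{equation}\label{moment3}
\sum_{x\in U(F)}H(x)^{-\sigma}Q(x)^{\eta_1}<\infty,\qquad\eta_1=\eta(1-1/\tau).
\end{equation}
By Lemma \ref{param}, for $\Re(s)>1$ we have
\begin{equation}\label{unfold}
Z(s)=\sum_k\int_We^{-s\ell(t)}\sum_{y\in\mathcal Y_k}\phi_s(\gamma_t^{-1}y)\,w_s(y)\,dt,
\end{equation}
where
$$
\phi_s=\chi\cdot\exp\Big(-s\lambda_k-s\sum_{v\in S}g_v\circ\pi_k\Big),\qquad
w_s(y)=\prod_{v\in P(y)}w_{v,s}(y).
$$
Here $w_{v,s}(y)$ is $e^{-sg_v(\pi_k(y))}$ if $y\in V^\circ(\OO_v)$, and $0$ otherwise.

We truncate both factors. Let $\omega:\R\to[0,1]$ be a Lipschitz function equal to $0$ up to $1/2$ and to $1$ from $1$ on. Let $K\ge1$ be a constant to be chosen. For $A\ge1$ put
$$
\phi_s^A=\phi_s\prod_{v\in S}\omega(A\delta_v),\qquad
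w_s^A(y)=\sum_{P,P'}(-1)^{|P'|}\prod_{v\in P}w_{v,s}(y).
$$
The sum is over disjoint subsets $P,P'\subset P(y)$ with
$$
\prod_{v\in P}\delta_v(y)\ge A^{-1},\qquad\prod_{v\in P'}q_v\le A^K .
$$
The function $\phi^A_s$ extends by zero to $V(F_S)$, and $w_s^A$ is defined on all of $V(\OO_S)$. Let $Z_A(s)$ be given by \eqref{unfold} with $\phi_s^A$ and $w_s^A$ in place of $\phi_s$ and $w_s$.

\begin{lem}\label{approx}
If $K$ is large enough, then $Z(s)-Z_A(s)\ll_\sigma A^{-\eta_1}$ on each line $\Re(s)=\sigma\in(1,2]$.
\end{lem}

\begin{proof}
First omit the restriction on the size of $P'$. The sum over $P'$ then forces $P=P(y)$. So each term of \eqref{unfold} is multiplied by a number in $[0,1]$, which equals $1$ if $Q(y)\le A$. By \eqref{moment3}, this changes $Z(s)$ by $O(A^{-\eta_1})$.

Restoring the restriction affects only the terms with $Q(y)>A^K$. By Definition \ref{corr}, such a term changes by
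$$
\ll A^{C_1}3^{|P(y)|}\chi(\gamma_t^{-1}y)\ll A^{C_1}Q(y)^{\eta/2}\chi(\gamma_t^{-1}y),
$$
where $C_1$ depends neither on $K$ nor on $\sigma$. By \eqref{moment}, the total change is $O(A^{C_1-K\eta/2})$.
\end{proof}

We fix such a $K$.

\begin{lem}\label{cont}
There are $\delta_0>0$ and $C_2$, independent of $A$, such that $(s-1)^bZ_A(s)$ is holomorphic and $O(A^{C_2}(1+|s|)^{b+1})$ for $1-\delta_0\le\Re(s)\le2$.
\end{lem}

\begin{proof}
For each $k$ and all $t\in\R^r$ put
$$
\sigma_s(t)=e^{-\sum t_i}\sum_{y\in V(\OO_S)}\phi^A_s(\gamma_t^{-1}y)\,w^A_s(y).
$$
Only points of $R(F)$ contribute, so $\sigma_s(t)=0$ unless all $t_i\ge-t_0$. If $t\in W$, only points of $\mathcal Y_k$ contribute. Thus $Z_A(s)$ is a finite sum of integrals of the shape considered in Proposition \ref{laplace}. It remains to check the hypothesis on differences, for $0\le\Re(s)\le2$.

By Definition \ref{corr}(i), the function $\phi_s^A$ has H\"older norm $\ll(1+|s|)A^{O(1)}$ for a fixed exponent. Its support lies in that of $\chi$. By Definition \ref{corr}(ii), the function $w_s^A$ is a linear combination of $\ll A^{O(1)}$ indicator functions of residue classes. Their moduli $\mathfrak q$ have norm at most $A^{O(1)}$, and the coefficients are at most $A^{O(1)}$.

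Let $\phi$ be a function on $F_i\otimes_FF_S$ of H\"older norm at most $1$, supported in a fixed compact set. For any residue class modulo $\mathfrak q$ and $t_i\ge-t_0$, one has
\begin{equation}\label{riemann}
e^{-t_i}\sum_{y_i\text{ in the class}}\phi(\gamma_t^{-1}y_i)=c(\mathfrak q)\int\phi+O\big(N(\mathfrak q)^{O(1)}e^{-ct_i}\big),
\end{equation}
with a fixed $c>0$ and with $c(\mathfrak q)$ independent of $t$. To see this, cut the support into cells of diameter $O(\xi)$, each the product of an archimedean cube and a coset at the finite places of $S$. Replace $\phi$ by a constant on each cell. The points in a cell are those of a translated lattice in a dilated cube. Their number differs from its expected value by $\ll(N(\mathfrak q)/\xi)^{O(1)}e^{t_i(1-1/[F_i:\Q])}$. Now take $\xi$ to be a small power of $e^{-t_i}$.

Apply \eqref{riemann} to the sum over $y_i$, and sum trivially over the $O(e^{t_j})$ values of each other $y_j$. This gives
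$$
\sigma_s(t+h\mathbf 1_i)-\sigma_s(t)\ll(1+|s|)A^{O(1)}e^{-ct_i}\qquad(h\ge0).
$$
For $t_i<-t_0$ the same estimate follows from the trivial bound for $\sigma_s$.
\end{proof}

Apply Lemma \ref{lines} to $F_j=(s-1)^b(Z_{2^{j+1}}-Z_{2^j})$. It shows that
$$
(s-1)^bZ(s)=(s-1)^bZ_1(s)+\sum_{j\ge0}F_j(s)
$$
extends to a half-plane $\Re(s)>1-\delta$, with polynomial growth in vertical strips. We still have to prove that it does not vanish at $1$.

\begin{lem}\label{lower}
As $s\to1^+$, one has $Z(U,H_0,s)\gg(s-1)^{-b}$.
\end{lem}

\begin{proof}
Since $T(F)$ is Zariski dense, finitely many translates of $U$ by rational points cover $T$. A translation changes $H_0$ by a bounded factor. So we may assume that $U=T$.

Let $I$ be the set of coordinates which do not vanish identically on $\Phi$. Let $\Omega=\prod\Omega_i$ be a small box around $1\in R(F_S)$ on which $\chi\gg1$. For $t_J$ near $0$ and all $t_i$, $i\in I$, large, we count the primitive points $y=(y_I,1)\in\gamma_t\Omega$.

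If $y\notin V^\circ(\OO_v)$, then two geometric coordinates of $y$ vanish modulo $v$. So $y_I$ lies in one of $O(1)$ ideals of $\prod_{i\in I}\OO_{F_i,S}$ of index at least $q_v^2$. An ideal of index $q$ in $\OO_{F_i,S}$ has $O(e^{t_i}/q)$ nonzero elements in $\gamma_t\Omega_i$. Indeed, by the product formula these elements and $0$ are at mutual distance $\gg q^{1/[F_i:\Q]}$. Hence the places with $q_v>z$ exclude $O(e^{\sum t_i}/z)$ points.

The conditions at the places with $q_v\le z$ are congruences. Their densities are positive and equal to $1-O(q_v^{-2})$. Taking $z$ large and fixed, we find $\gg e^{\sum t_i}$ primitive points.

This applies to all $t\in O+\Phi$, for a suitable nonempty bounded open set $O\subset W$. The form $\kappa$ is bounded on $O+\Phi$. By Lemma \ref{param},
$$
Z(T,H_0,s)\gg\int_{O+\Phi}e^{-(s-1)\ell(t)}dt\gg(s-1)^{-b}.
$$
\end{proof}

Let $\tau'>0$ be small. By part (i) of Theorem \ref{core}, the correction $-\tau'g$ satisfies the hypothesis of part (ii). The continuation already established gives $Z(U,H_0e^{-\tau'g},s)\ll(s-1)^{-b}$ as $s\to1^+$. By H\"older's inequality,
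$$
Z(U,H_0,s)^{1+\tau'}\le Z(s)^{\tau'}\,Z(U,H_0e^{-\tau'g},s).
$$
Together with Lemma \ref{lower}, this yields $Z(s)\gg(s-1)^{-b}$. Theorem \ref{core} is proved. \qed

\section{Adjoint toric classes}

For an effective $\R$-divisor $\Delta$, let $\beta(\Delta)$ be the codimension of the smallest face of the effective cone containing its class. It is zero exactly when $\Delta$ is big.

\begin{lem}\label{face}
Let $p:Y'\to Y''$ be a birational morphism of smooth projective varieties. Let $\Delta$ be an effective $\R$-divisor on $Y'$ whose support contains every exceptional divisor $E$. Then $\beta(\Delta)=\beta(p_*\Delta)$.
\end{lem}

\begin{proof}
The span of the face of $\Delta$ consists of the classes $u$ such that $\Delta\pm\e u\in\Eff(Y')$ for small $\e>0$. So $p_*$ maps it into the span of the face of $p_*\Delta$. Conversely, $\Delta\ge c(p^*p_*\Delta+\sum E)$ for some $c>0$, and $u-p^*p_*u$ is a combination of the $E$. Thus the first span is the full preimage of the second under the surjection $p_*$.
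\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $a=a(L)$, and identify $Y^\circ=Y\setminus\Supp\Delta$ with an open subset of a toric variety $X$. Resolve the closure of the graph without changing $Y^\circ$. We obtain a smooth projective variety $\widetilde Y$ with birational morphisms
$$
\mu:\widetilde Y\to Y,\qquad\nu:\widetilde Y\to X .
$$
All their exceptional divisors lie in $\Supp\mu^*\Delta$.

The class $L_0=\nu_*\mu^*L$ is big. The effective divisor $\widetilde\Delta=\mu^*\Delta+K_{\widetilde Y/Y}$ pushes forward to $\Delta$ on $Y$, and to a divisor of class $aL_0+K_X$ on $X$. By Lemma \ref{face}, $\beta(\nu_*\widetilde\Delta)=b(L)\ge1$. Therefore
$$
a(L_0)=a(L),\qquad b(L_0)=b(L).
$$

Let $\Gamma\subset X$ be the image of the exceptional locus of $\nu$, put $U_0=U_\Gamma\cap Y^\circ$, and let $U\subset U_0$. Write
$$
\mu^*L=\nu^*L_0+\sum\epsilon_EE,
$$
the sum being over the exceptional divisors of $\nu$. Then $H=H_0e^g$ on $U(F)$, with $g=\sum g_v$. Locally on $\widetilde Y(F_v)$, the function $g_v$ is a H\"older function minus $\sum\epsilon_E\log|z_E|_v$, where $z_E$ is a local equation of $E$. For almost all $v$, it is $\log q_v$ times the intersection multiplicity with $\sum\epsilon_EE$ on an integral model.

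We claim that $g$ is a correction along $\Gamma$. On $U$ the map $\nu^{-1}$ is given by finitely many tuples of forms which have no common zero in $U$. By the Nullstellensatz, at each $x\in U(F_v)$ one of the tuples has normalized size $\gg\delta_v(x)^C$. Hence
$$
d_v(\nu^{-1}x,\nu^{-1}x')\ll d_v(x,x')\,\delta_v(x)^{-C}.
$$
Since $E$ does not meet $\nu^{-1}(U)$, we have likewise $|z_E(\nu^{-1}x)|_v\gg\delta_v(x)^C$. For almost all $v$ the implied constants are $1$. The two estimates give conditions (i) and (ii) of Definition \ref{corr}, after increasing $C$.

For large $C'$ the divisor $C'\mu^*\Delta+\sum\epsilon_EE$ is effective, and its support does not meet $U$. So $e^g\gg H_\Delta^{-C'}$ on $U(F)$, where $H_\Delta\gg1$ is a height attached to $\Delta$. If $\tau>1$ is close to $1$, then
$$
(H_0e^{\tau g})^a\gg H^aH_\Delta^{-aC'(\tau-1)}\gg H^aH_\Delta^{\theta-1}.
$$
The right side is a height attached to $-K_Y+\theta\Delta$. We shrink $U_0$ so that this class has linear growth on it. Theorem \ref{core}(ii) now gives the result.

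If $Y=X$ is toric, take $\Delta$ supported on the boundary and $\widetilde Y=X$. Then $\Gamma=\emptyset$ and $U_0=T$. The class $-K_X$ has linear growth on $T$ by Theorem \ref{core}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{uncond}]
(i) We have just seen that the local heights of $\sum E$ form a correction. By Theorem \ref{core}(i), the class $\nu^*(-K_X)-\epsilon_0\sum E$ has linear growth for small $\epsilon_0\in(0,1)$. We may assume that it is big. The class $a(L_0)L$ exceeds it by an effective divisor, so $L$ is big.

Write $K_Y=\nu^*K_X+\sum k_EE$, where $k_E\ge1$. Let $\Delta_0$ be an effective divisor of class $a(L_0)L_0+K_X$. The divisor
$$
\Delta=\nu^*\Delta_0+\sum(k_E+a(L_0)\epsilon_E)E
$$
has class $a(L_0)L+K_Y$. It is effective and not big, and it contains the exceptional locus. Hence $a(L)=a(L_0)$ and $L$ is adjoint toric. For $\theta<1$ close to $1$, the class $-K_Y+\theta\Delta$ still exceeds $\nu^*(-K_X)-\epsilon_0\sum E$ by an effective divisor. So Theorem \ref{main} applies. Finally, our cone contains the sum of the pullback of an ample class and a small ample class on $Y$, and this sum is ample.

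(ii) Write $\PP^n=\PP(F^{n+2}/F(1,\dots,1))$, with the points $p_i$ given by the basis vectors. Let $E_i$ be the exceptional divisors, and let $E_{ij}$ be the strict transform of the hyperplane $x_i=x_j$. This hyperplane contains all the points except $p_i$ and $p_j$.

These divisors generate $\Eff(Y)$. Indeed, a hypersurface of degree $e$ has multiplicities $0\le m_i\le e$ at the $p_i$. Moreover $\sum m_i\le ne$, because the rational normal curves through all the $p_i$ cover a dense subset of $\PP^n$. So $(m_i/e)$ is a convex combination of vectors of zeros and ones having at most $n$ ones.

As $L$ is not proportional to $K_Y$, we can choose $\Delta$ containing some $E_i$ or some $E_{ij}$. The complement of $E_i$ is open in the blow-up of $\PP^n$ in $n+1$ general points, which is toric. On the complement of $E_{12}$ consider the functions
$$
(x_k-x_1)/(x_2-x_1),\qquad 3\le k\le n+2 .
$$
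They embed this complement in the blow-up of $(\PP^1)^n$ in $(0,\dots,0)$ and $(1,\dots,1)$, as the open set where at most one coordinate is infinite. This blow-up is toric as well. So $L$ is adjoint toric. By Proposition \ref{growth} we may take $\theta=0$.

(iii), (iv) Let $a(L)L+K_Y=\Delta^++\Delta^-$ be the Zariski decomposition. The negative part $\Delta^-$ is supported on disjoint lines. The nef part $\Delta^+$ has square zero, so it is zero or a multiple of the fibre of a conic bundle.

In the first case, contract the lines in $\Delta^-$. By Lemma \ref{face} we obtain a split del Pezzo surface of Picard rank $b(L)\le4$, and this is toric. In the second case, represent $\Delta^+$ by a divisor containing all the singular fibres. Contracting one component of each gives a Hirzebruch surface. In both cases $L$ is adjoint toric.

We use a theorem of Browning and Swarbrick Jones \cite{BS}: if a quartic del Pezzo surface over a number field contains a smooth conic defined over that field, then it has $O_\e(B^{1+\e})$ rational points of anticanonical height at most $B$ outside its lines. This gives (iii), with $\theta=0$.

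On a cubic surface the same theorem shows that $-K_Y+E$ has linear growth for each line $E$, this class being the pullback of the anticanonical class of a split quartic surface. We now argue by convexity, in the manner of \cite{MT}. The class of $\Delta$ is a combination $\sum c_EE$ of lines with $c_E\ge0$, and
$$
\sum c_E=-K_Y\cdot\Delta=a(L)(-K_Y\cdot L)-3>1 .
$$
For $\theta=1/\sum c_E<1$, the class $-K_Y+\theta\Delta$ is a convex combination of the classes $-K_Y+E$. This gives (iv).
\end{proof}

\section{Heights of conical functions}

By the product formula, $H_\varphi$ does not change when an element of $M^G_\R$ is added to $\varphi$. In this section all fans are complete, regular, projective and $G$-invariant. There are such fans with arbitrarily narrow cones, and with any finite set of prescribed rational rays. To obtain one, subdivide equivariantly the fan of a suitable $G$-stable arrangement of rational hyperplanes \cite{CHS}. The {\em interpolation} of a conical function on a fan is the piecewise linear function with the same values on the rays.

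\begin{lem}\label{conv}
Let $\psi$ be a conical function with $\psi\ge1$ on $N\setminus0$. Suppose that $\psi+m$ is positive outside $0$ for some $m\in M^G_\R$. Then $Z(T,H_\psi,s)$ converges for $s>1$.
\end{lem}

\begin{proof}
Let $\e>0$. On a fan with narrow cones, the interpolation $\psi_0$ satisfies $\psi_0\le\psi+\e(\psi+m)$. It is at least $1$ on the generators of the rays. Hence $H_\psi^{1+\e}\ge H_{\psi_0}$, and $H_{\psi_0}$ is at least the anticanonical height of this fan. Apply Theorem \ref{core}(i) and let $\e\to0$.
\end{proof}

\begin{prop}\label{pos}
Let $\varphi$ be a positive conical function which is H\"older continuous on the sphere with some positive exponent. Let $m$ lie in the relative interior of $\mathcal F_{a(\varphi)}$. If $\psi=a(\varphi)\varphi+m$ is positive on $N_\R\setminus0$, then $\mathcal N$ is finite and $Z(T,H_\varphi,s)$ is of type $(a(\varphi),b(\varphi))$.
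\end{prop}

\begin{proof}
By the choice of $m$, we have $\mathcal N=\{n\in N\mid\psi(n)=1\}$. Since $\psi(u)\gg|u|$, this is a finite set of primitive vectors, and $\psi\ge1+c$ on all other nonzero lattice vectors, for some $c>0$. The minimality of $a(\varphi)$ shows that $\mathcal N\ne\emptyset$.

Suppose that $m'\in M^G_\R$ is nonnegative on $\mathcal N$. Then $m+\e m'\in\mathcal F_{a(\varphi)}$ for small $\e>0$, and so $m'$ vanishes on $\mathcal N$. By duality of polyhedral cones, the elements of $\mathcal N$ satisfy a $G$-invariant linear relation with all coefficients positive.

Choose a fan having the elements of $\mathcal N$ among the generators of its rays. Let $X$ be its toric variety, $\psi_0$ the interpolation of $\psi$, and $L_0$ the class of $\psi_0$. In the notation of Section 3, $\kappa_i=\psi(e_i)-1\ge0$, where $e_i$ generates a ray of the $i$-th orbit. The face $\Phi$ is the cone of nonnegative $G$-invariant relations among the elements of $\mathcal N$. By the preceding paragraph it has dimension $b(\varphi)\ge1$. Hence $a(L_0)=1$ and $b(L_0)=b(\varphi)$.

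Let $\Gamma$ be the union of the orbits of codimension at least two, so that $U_\Gamma=T$. We check that $g_v(x)=(\psi-\psi_0)(\overline x_v)$ is a correction along $\Gamma$. For $v\in S$ this follows from $|\overline x_v|\ll1-\log\delta_v(x)$ and
$$
|\psi(u)-\psi(u')|\ll|u-u'|^\alpha(|u|+|u'|)^{1-\alpha}.
$$
For almost all $v$, the coordinates of $\overline x_v/\log q_v$ in its cone are the intersection multiplicities of $x$ with the geometric boundary divisors. If $\delta_v(x)=q_v^{-n}<1$, they are $O(n)$, and so are determined by $x$ modulo $\mathfrak p_v^{Cn}$. If $x$ does not reduce into $\Gamma$, then $\overline x_v$ lies on a ray, and $g_v(x)=0$.

For $\tau>1$ close to $1$, the function $\psi_0+\tau(\psi-\psi_0)$ equals $1$ on $\mathcal N$ and is everywhere at least $\psi/(1+c)$. Lemma \ref{conv} therefore provides the hypothesis of Theorem \ref{core}(ii). It remains to note that $H_0e^g=H_\psi=H_\varphi^{a(\varphi)}$.
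\end{proof}

\begin{proof}[Proof of Theorem \ref{conical}]
We write $\widehat u=u/|u|$, for a Euclidean norm.

(i) Let $\psi$ be defined as in Proposition \ref{pos}. It is at least $1$ on $N\setminus0$, and hence nonnegative. Suppose that it vanishes at a unit vector $w$. This direction is irrational, so $d\ge2$. By Dirichlet's theorem there are infinitely many $n\in N$ with $|\widehat n-w|\ll|n|^{-d/(d-1)}$. If $\alpha$ is the H\"older exponent, then for these $n$
$$
1\le\psi(n)\ll|n|^{1-\alpha d/(d-1)} .
$$
This is impossible for $\alpha>1-1/d$. So Proposition \ref{pos} applies.

(ii) Let $N=\Z^d$ with the standard norm, and let $\alpha=1-1/d$. Choose a badly approximable direction $w$, so that $K|\widehat n-w|^\alpha\ge2/|n|$ for some constant $K$ and all $n\ne0$. For a unit vector $u$ put
$$
f(u)=\sup_{n\in N\setminus0}\big(|n|^{-1}-K|u-\widehat n|^\alpha\big).
$$
Then $|f(u)-f(u')|\le K|u-u'|^\alpha$ and $f(\widehat n)\ge1/|n|$. It follows that $0\le f\le1$.

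If $u$ is a rational direction, then $f(u)>0$, so the supremum is attained at some $n$. For this $n$,
$$
f(\widehat n)\le f(u)+K|u-\widehat n|^\alpha=1/|n| .
$$
Each individual term of the supremum is negative near $w$. Letting $u\to w$, we therefore obtain infinitely many $n$ with $f(\widehat n)=1/|n|$. Their directions tend to $w$, since $K|u-\widehat n|^\alpha<1/|n|$. Now put
$$
\psi(u)=\max\Big(|u|f(\widehat u),\ \tfrac13|u|-\tfrac23\langle u,w\rangle\Big),\qquad
\varphi(u)=\psi(u)+\tfrac13\langle u,w\rangle .
$$
Distinguishing the sign of $\langle u,w\rangle$, we see that $\varphi$ is positive. It has H\"older exponent $\alpha$. By Lemma \ref{conv}, the zeta function of $H_\varphi=H_\psi$ converges for $s>1$.

The function $\psi$ equals $1$ at the standard basis vectors, at their negatives, and at infinitely many other lattice points. For $0<\e<1$, let $\psi_\e(u)=\max(\psi(u),\e|u|)$. For this function $a(\psi_\e)=1$ and $\mathcal F_1=\{0\}$. So Proposition \ref{pos} applies to it, with
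$$
b(\psi_\e)=\#\{n\in N\mid\psi(n)=1,\ |n|\le1/\e\}-d .
$$
Since $H_\varphi\le H_{\psi_\e}$, we get $Z(T,H_\varphi,s)\gg_\e(s-1)^{-b(\psi_\e)}$. Finally, $b(\psi_\e)\to\infty$ as $\e\to0$.
\end{proof}

\section{Appendix: linear growth for blow-ups of projective space}

For $n=2$ the following bound goes back to Manin and Tschinkel \cite{MT}.

\begin{prop}\label{growth}
Let $Y$ be the blow-up of $\PP^n$, $n\ge2$, in $n+2$ rational points in general position. Then $-K_Y$ has linear growth.
\end{prop}

\begin{proof}
We use the coordinates of Section 5. Let $U$ be the open set where $x_1,\dots,x_{n+2}$ are distinct, and put $x_0=\infty$. Then $U(F)$ is the set of orbits of $\mathrm{PGL}_2(F)$ on the $(n+3)$-tuples of distinct points of $\PP^1(F)$, and this action is free. Put
$$
\rho_v=\max_{i,j}|x_i-x_j|_v,\qquad\rho_{v,k}=\max_{i,j\ne k}|x_i-x_j|_v,\qquad r_v=\min_k\rho_{v,k},
$$
with indices running from $1$ to $n+2$. A local height of $E_k$ is $\rho_v/\rho_{v,k}$. For $k\ne k'$ one has $\max(\rho_{v,k},\rho_{v,k'})\asymp\rho_v$, with equality at the finite places. Therefore the anticanonical height is
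$$
H(x)\asymp\prod_v\rho_v^{n+1}(r_v/\rho_v)^{n-1}=\prod_v\rho_v^2\,r_v^{n-1}.
$$

For $g\in\mathrm{PGL}_2(\A_F)$ and a point $z\in\PP^1(F)$ with homogeneous coordinates $\mathbf z$, let
$$
H(g,z)=\prod_v\|g_v\mathbf z\|_v\,|\det g_v|_v^{-1/2}.
$$
At each place choose $k$, and $i,j\ne k$, with $|x_j-x_i|_v=\rho_{v,k}=r_v$. Let $g_v$ be the map $z\mapsto(z-x_i)/(x_j-x_i)$. The local factor of $H(g,x_l)$ is $r_v^{-1/2}$ for $l=0$. It is $\ll\rho_vr_v^{-1/2}$ for $l=k$, and $\ll r_v^{1/2}$ for the other $n+1$ indices. The implied constants are $1$ at the finite places. Hence $\prod_lH(g,x_l)^2\ll H(x)$.

This bound persists when $g$ is multiplied on the left by an element of a fixed compact neighbourhood of $1$. So $H(x)^{-s/2}$ is majorized by the integral of $\prod_lH(g,x_l)^{-s}$ over $\mathrm{PGL}_2(\A_F)$. Summing over $x$, we get
$$
\sum_{x\in U(F)}H(x)^{-s/2}\ll\int_{\mathrm{PGL}_2(\A_F)/\mathrm{PGL}_2(F)}\ \sum_{\substack{z_0,\dots,z_{n+2}\\ \text{distinct}}}\ \prod_lH(g,z_l)^{-s}\,dg .
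$$

By reduction theory \cite[Chapter 5]{PR}, we may integrate over a Siegel set. There $\lambda=H(g,\infty)$ is bounded above, the other coordinates range over compact sets, and the measure in $\lambda$ is $\lambda\,d\lambda$. On this set, $\sum_{z\ne\infty}H(g,z)^{-s}$ is comparable to its mean over the translations $z\mapsto z+u$, $u\in\A_F/F$. The mean is a constant multiple of
$$
\lambda^{s-2}\int_{\A_F}\prod_v\|(u_v,1)\|_v^{-s}\,du ,
$$
and the integral is finite for $s>2$. At most one of the $z_l$ is $\infty$. So for $s>2$ the series is
$$
\ll\int_0^{O(1)}\lambda^{-s}\lambda^{(n+2)(s-2)}\,\lambda\,d\lambda
=\int_0^{O(1)}\lambda^{(n+1)(s-2)}\,\frac{d\lambda}{\lambda}<\infty .
$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} V.~Batyrev, {\em Canonical models of toric hypersurfaces}, Algebr. Geom. 10 (2023), 394--431.

\bibitem{BM} V.~Batyrev, Yu.~Manin, {\em Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

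\bibitem{BT} V.~Batyrev, Yu.~Tschinkel, {\em Height zeta functions of toric varieties}, J. Math. Sci. 82 (1996), 3220--3239; arXiv:alg-geom/9606003.

\bibitem{BT2} V.~Batyrev, Yu.~Tschinkel, {\em Rational points on some Fano cubic bundles}, C. R. Acad. Sci. Paris S\'er. I 323 (1996), 41--46.

\bibitem{BD} C.~Bernert, U.~Derenthal, {\em Points of bounded height on quintic del Pezzo surfaces over number fields}, preprint (2024).

\bibitem{Bh} M.~Bhargava, {\em The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{Br1} R.~de la Bret\`eche, {\em Compter des points d'une vari\'et\'e torique}, J. Number Theory 87 (2001), 315--331.

\bibitem{Br2} R.~de la Bret\`eche, {\em Nombre de points de hauteur born\'ee sur les surfaces de del Pezzo de degr\'e $5$}, Duke Math. J. 113 (2002), 421--464.

\bibitem{BS} T.~D.~Browning, M.~Swarbrick Jones, {\em Counting rational points on del Pezzo surfaces with a conic bundle structure}, Acta Arith. 163 (2014), 271--298.

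\bibitem{CLT} A.~Chambert-Loir, Yu.~Tschinkel, {\em Fonctions z\^eta des hauteurs des espaces fibr\'es}, Progr. Math. 199, Birkh\"auser (2001), 71--115; arXiv:math/0003013.

\bibitem{CHS} J.-L.~Colliot-Th\'el\`ene, D.~Harari, A.~Skorobogatov, {\em Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. 23 (2005), 161--170.

\bibitem{CS} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, {\em La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 175--229.

\bibitem{Cox} D.~Cox, {\em The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4 (1995), 17--50.

\bibitem{Ek} T.~Ekedahl, {\em An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

\bibitem{Es} D.~Essouabri, {\em Manin's conjecture on toric varieties with different heights}, arXiv:0711.1520.

\bibitem{FL} C.~Frei, D.~Loughran, {\em Rational points and non-anticanonical height functions}, Proc. Amer. Math. Soc. 147 (2019), 3209--3223.

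\bibitem{Hu} Z.~Huang, {\em Equidistribution of rational points and the geometric sieve for toric varieties}, arXiv:2111.01509.

\bibitem{MT} Yu.~Manin, Yu.~Tschinkel, {\em Points of bounded height on del Pezzo surfaces}, Compositio Math. 85 (1993), 315--332.

\bibitem{PA} G.~Y.~Peralta Alvarez, {\em Heights on toric varieties for singular metrics: Global theory}, arXiv:2603.08243.

\bibitem{PR} V.~Platonov, A.~Rapinchuk, {\em Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Sal} P.~Salberger, {\em Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998), 91--258.

\bibitem{San} T.~Santens, {\em Manin's conjecture for integral points on toric varieties}, arXiv:2312.13914.

\bibitem{TTT} R.~Takloo-Bighash, S.~Tanimoto, Yu.~Tschinkel, {\em Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

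\bibitem{YZ} X.~Yuan, S.-W.~Zhang, {\em Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}

\end{document}
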